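\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\AZ}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Nonlinear potentials of unrectifiable measures]
{Failure of Lipschitz regularity for nonlinear potentials of unrectifiable measures}
\author{Claude}
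\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any strictly convex $C^1$ function in $\R^{n+1}$, and let $u$ be a Lipschitz function such that $\dv DF(\nabla u)$ is a measure. We show that the part of this measure with positive upper $n$-dimensional density is $n$-rectifiable. We deduce that, in every dimension and for every $1<p<\infty$, a compact set with $\sigma$-finite $\HH^n$ measure is removable for Lipschitz $p$-harmonic functions if and only if it is purely $n$-unrectifiable. We also prove that AD-regular sets which are uniformly non-removable are uniformly rectifiable. Both statements hold for the minimal surface equation too. This extends to nonlinear equations the theorems of Eiderman, Nazarov and Volberg and of Nazarov, Tolsa and Volberg on the codimension one Riesz transform. The proofs use no singular integrals.
\end{abstract}

\maketitle
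\tableofcontents

\section{Introduction}

This paper is about the geometry of measures whose potential has a bounded gradient, when the equation that defines the potential is nonlinear. For a Radon measure $\mu$ in $\R^{n+1}$, $n\geq1$, set
$$\Theta^{n,*}(x,\mu)=\limsup_{r\to0}\frac{\mu(B(x,r))}{(2r)^n},\qquad
\Theta^{n}_*(x,\mu)=\liminf_{r\to0}\frac{\mu(B(x,r))}{(2r)^n}.$$
A non-zero measure is totally irregular if the first quantity is positive and the second is zero almost everywhere. Eiderman, Nazarov and Volberg \cite{ENV} proved that for such a measure the $n$-dimensional Riesz transform, which is the gradient of the Newtonian potential, is unbounded in $L^2(\mu)$.

A set is $n$-rectifiable if $\HH^n$-almost all of it lies in a countable union of Lipschitz graphs, and purely $n$-unrectifiable if it meets every Lipschitz graph in an $\HH^n$-null set. A measure is $n$-rectifiable if it is carried by an $n$-rectifiable set and is absolutely continuous with respect to $\HH^n$. A closed set $E$ is $n$-AD-regular if $\HH^n(E\cap B(x,r))\approx r^n$ for $x\in E$ and $0<r\leq\diam E$. It is uniformly $n$-rectifiable if, in addition, a fixed proportion of each such $E\cap B(x,r)$ is covered by the image of an $n$-dimensional ball of radius $r$ under a map with a fixed Lipschitz constant.

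Nazarov, Tolsa and Volberg \cite{NToV} solved the David-Semmes problem in codimension one: an $n$-AD-regular set on which the Riesz transform is bounded is uniformly $n$-rectifiable. In \cite{NToV2} they combined this with \cite{ENV} to show that a compact set with finite $\HH^n$ measure is removable for Lipschitz harmonic functions precisely when it is purely $n$-unrectifiable. The planar case is due to David and Mattila \cite{DM}, and its counterpart for analytic capacity is David's solution of Vitushkin's conjecture \cite{Da}.

Conde-Alonso, Mourgoglou and Tolsa \cite{CMT} carried the theorem of \cite{ENV} over to the operators $\dv(A(x)\nabla\,\cdot\,)$ with H\"older continuous coefficients. The same was done for \cite{NToV,NToV2} in \cite{PPT}, and for coefficients of Dini mean oscillation type in \cite{MMPT}. For the Riesz transform itself, D\k{a}browski and Tolsa \cite{DT} have characterized the measures on which it is bounded in codimension one, and a solution of the David-Semmes problem in higher codimension has been announced in \cite{OA}. See \cite{To2} for a survey. All these works concern linear operators given by a kernel.

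Our purpose is to show that, in codimension one, neither linearity nor uniform ellipticity is needed for rectifiability. Throughout the paper, $F:\R^{n+1}\to\R$ is a {\it strictly convex function of class $C^1$}, $a=DF$, and
$$\AZ u=\dv a(\nabla u)$$
in the sense of distributions. The choice $F(\xi)=|\xi|^p/p$, $1<p<\infty$, gives the $p$-Laplacian, and $F(\xi)=(1+|\xi|^2)^{1/2}$ gives the minimal surface operator. Very degenerate examples such as $\sum_i|\xi_i|^{p_i}$, $p_i>1$, are allowed too. For some statements we need the strong maximum principle. We call $F$ {\it regular} if it is $C^2$ with positive definite Hessian away from the origin, and either the same holds at the origin or $F$ is positively homogeneous of some degree $p>1$. The first two examples are regular. We write
$$u_{x,r}(y)=\frac{u(x+ry)-u(x)}r.$$

Our main theorem reads as follows.

\begin{ltheorem}\label{teoA}
Let $u$ be locally Lipschitz in an open set $\Omega\subset\R^{n+1}$, and suppose that $\mu=\AZ u$ is a signed Radon measure. Let $J=\{x\in\Omega:\Theta^{n,*}(x,|\mu|)>0\}$.
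\begin{itemize}
\item[(a)] The restriction of $|\mu|$ to $J$ is $n$-rectifiable. In particular, $|\mu|$ is not totally irregular.
\item[(b)] If $F$ is regular, then $u$ is differentiable at $|\mu|$-a.e.\ $x\notin J$. For $|\mu|$-a.e.\ $x\in J$, the functions $u_{x,r}$ converge locally uniformly, as $r\to0$, to the maximum or to the minimum of two different linear functions.
\end{itemize}
\end{ltheorem}

A compact set $E$ is {\it removable for Lipschitz solutions} of $\AZ u=0$ if, for every open $\Omega\supset E$, each locally Lipschitz function in $\Omega$ that solves the equation in $\Omega\setminus E$ solves it in $\Omega$. For $p$-harmonic functions which are H\"older continuous with exponent less than one, Kilpel\"ainen and Zhong \cite{KZ} characterized removability by the vanishing of a Hausdorff measure. At the Lipschitz endpoint the answer depends on the geometry of the set.

\begin{ltheorem}\label{teoB}
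Let $E\subset\R^{n+1}$ be a compact set with $\sigma$-finite $\HH^n$ measure. If $E$ is purely $n$-unrectifiable, then it is removable for Lipschitz solutions of $\AZ u=0$. The converse holds if $F$ is $C^2$ with positive definite Hessian near some point.

In particular, for every $1<p<\infty$, $E$ is removable for Lipschitz $p$-harmonic functions if and only if it is purely $n$-unrectifiable.
\end{ltheorem}

The third result is a nonlinear version of the codimension one David-Semmes theorem.

\begin{ltheorem}\label{teoC}
Let $F$ be regular and let $E\subset\R^{n+1}$ be $n$-AD-regular. Suppose that there are $L,c_0>0$ with the following property. For every ball $B$ centered in $E$ with $r(B)\leq\diam E$ there is an $L$-Lipschitz function $u$ such that, in $2B$, $\AZ u$ is a positive measure $\mu$ carried by $E$, and $\mu(B)\geq c_0\,r(B)^n$. Then $E$ is uniformly $n$-rectifiable.
\end{ltheorem}

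If the Riesz transform is bounded in $L^2(\mu)$ and $\mu$ has polynomial growth of degree $n$, a standard duality argument (see \cite[Chapter 4]{To1}) gives, for each ball $B$, a function $0\leq h\leq\chi_B$ with $\int h\,d\mu\gtrsim\mu(B)$ such that the Newtonian potential of $h\mu$ is Lipschitz, with uniform bounds. So for $F(\xi)=|\xi|^2/2$ we obtain new proofs of the main results of \cite{NToV,NToV2} and of the case $s=n$ of \cite{ENV}.

The closest published nonlinear results that we know are those of Lewis and Vogel \cite{LV} and of Hofmann, Le, Martell and Nystr\"om \cite{HLMN} on $p$-harmonic measure. They deal with non-negative solutions that vanish on an AD-regular boundary. Here nothing is assumed about the values of $u$ on the singular set. On the other hand, we use translation invariance in an essential way, so our theorems do not contain the variable coefficient results of \cite{CMT,PPT}. We do not address sets of non-$\sigma$-finite measure or the converse of Theorem \ref{teoC}.

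Let us describe the argument. Inner variations provide a vector $b_u(x)$, defined $\mu$-a.e., which acts as the gradient of $u$ on the singular set. For the Laplacian it is the weak value of the Riesz transform, as in \cite{MV}. The key step is a maximal inequality, in the spirit of the maximal ergodic theorem, which shows that $b_u(x)$ is a true subgradient of $u$ at $\mu^+$-a.e.\ point. We prove it by solving an obstacle problem below an infimal convolution of $u$. The same fact can then be applied to the solution $w\leq u$ of that problem. At a contact point where $b_w\neq b_u$, the function $u$ has two subgradients, and such points form a rectifiable set. Where $b_w=b_u$, we show that $w$ keeps almost all the mass of $u$, and this forces the density to vanish.

The auxiliary tools of Section \ref{sec2} are variants of classical ones. Obstacle problems were applied to removability in \cite{KZ}, and they have recently been used to prove weak type bounds for Riesz transforms; see \cite{CJLL} and also \cite{OSS}.

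\subsection*{Notation}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ depending only on the fixed data, and $A\approx B$ if $A\lesssim B\lesssim A$. Balls are open, $r(B)$ is the radius of $B$, and $B_r=B(0,r)$. The positive and negative parts of a measure $\mu$ are $\mu^\pm$. Lipschitz functions are always assumed to be extended to $\R^{n+1}$ with the same constant. We denote by $\MM(\Omega)$ the class of Lipschitz functions $u$ for which $\mu_u:=\AZ u$ is a signed Radon measure in $\Omega$.

\section{Obstacle problems and the stress-energy tensor}\label{sec2}

\subsection{Elementary properties}
By mollification, for $u\in\MM(\Omega)$ the identity $\int\vphi\,d\mu_u=-\int a(\nabla u)\cdot\nabla\vphi$ holds for all Lipschitz $\vphi$ with compact support in $\Omega$. Also, $\mu_{u_{x,r}}(S)=r^{-n}\mu_u(x+rS)$. Replacing $u$ by $-u$ and $F(\xi)$ by $F(-\xi)$ changes the sign of $\mu_u$, so it will be enough to study $\mu_u^+$.

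Strict convexity gives $(a(\xi)-a(\xi'))\cdot(\xi-\xi')>0$ for $\xi\neq\xi'$. Testing with $(v-u-\ve)_+$, we obtain the comparison principle: if $\AZ v\geq\AZ u$ in a bounded open set and $v\leq u$ on its boundary, then $v\leq u$ inside.

If $u\in\MM(\Omega)$ is $L$-Lipschitz, then
\begin{equation}\label{eqgrowth}
\Theta^{n,*}(x,|\mu_u|)\leq C(F,L)\quad\mbox{for $|\mu_u|$-a.e.\ $x$.}
\end{equation}
Indeed, let $\vphi_r$ be a standard radially non-increasing cutoff for $B(x,r)$. Then $|\int\vphi_r\,d\mu_u|\lesssim r^n$. At $\mu_u^+$-a.e.\ $x$ we have $\mu_u^-(B(x,r))=o(\mu_u^+(B(x,r)))$, and so $\int\vphi_r\,d|\mu_u|\leq2\int\vphi_r\,d\mu_u$ for small $r$. The case of $\mu_u^-$ is symmetric. By \cite[Theorem 6.9]{Ma}, we get
\begin{equation}\label{eqdens}
|\mu_u|\lesssim\HH^n,\qquad |\mu_u|\bigl(\{x\in E:\Theta^{n,*}(x,|\mu_u|)=0\}\bigr)=0
\end{equation}
for every Borel set $E$ with $\sigma$-finite $\HH^n$ measure.

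\begin{lemma}\label{lemstab}
Let $u_k\in\MM(\Omega)$ be $L$-Lipschitz, with $|\mu_{u_k}|$ uniformly bounded on compact sets, and suppose that $u_k\to u$ locally uniformly. Then $\nabla u_k\to\nabla u$ in $L^1_{loc}(\Omega)$, $u\in\MM(\Omega)$, and $\mu_{u_k}\to\mu_u$ weakly.
\end{lemma}

\begin{proof}
Let $0\leq\vphi\in C_c^\infty(\Omega)$. Testing the equation for $u_k$ with $\vphi\,(u_k-u)$ shows that $\int\vphi\,a(\nabla u_k)\cdot\nabla(u_k-u)\to0$. By weak convergence, $\int\vphi\,a(\nabla u)\cdot\nabla(u_k-u)\to0$ as well. Subtracting and using strict monotonicity, we see that $\nabla u_k\to\nabla u$ locally in measure. The rest follows by dominated convergence.
\end{proof}

Since $|\int\vphi\,d\mu_{u_k}|\lesssim\|\nabla\vphi\|_1$, it is enough to check the bound for $\mu_{u_k}^-$ in this lemma. The next result is a form of Kato's inequality; compare \cite{BP}.

\begin{lemma}\label{lemkato}
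If $u,w\in\MM(\Omega)$ and $w\leq u$, then $\mu_w\leq\mu_u$ on the set $\{w=u\}$.
\end{lemma}

\begin{proof}
Put $G=u-w$ and $X=a(\nabla u)-a(\nabla w)$. Since $X\cdot\nabla G\geq0$, for $0\leq\vphi\in C_c^\infty(\Omega)$ we have
$$\int\vphi\,(1-G/\ve)_+\,d(\mu_u-\mu_w)\geq-\int(1-G/\ve)_+\,X\cdot\nabla\vphi.$$
Let $\ve\to0$. The right hand side tends to $0$ because $X=0$ Lebesgue a.e.\ in $\{G=0\}$.
\end{proof}

\subsection{The double obstacle problem}
We use the translation argument of Hilbert, Haar and Rad\'o; see \cite[Chapter 1]{Gi}.

\begin{lemma}\label{lemobs}
Let $\psi_-<\psi_+$ be $L$-Lipschitz in $\R^{n+1}$ and let $\Omega$ be a bounded open set. There is an $(L+1)$-Lipschitz function $w\in\MM(\Omega)$, with $\psi_-\leq w\leq\psi_+$ in $\R^{n+1}$, such that $\mu_w^+$ is carried by $\{w=\psi_+\}$ and $\mu_w^-$ is carried by $\{w=\psi_-\}$.
\end{lemma}

\begin{proof}
Let $\psi=\min(\psi_+,\psi_-+\dist(\cdot,B^c))$, where the ball $B$ is so large that $\psi=\psi_+$ in $\Omega$. Let $\mathcal C$ be the class of $(L+2)$-Lipschitz functions $v$ with $\psi_-\leq v\leq\psi$. They all coincide outside $B$. By compactness, lower semicontinuity and strict convexity, $I(v)=\int_BF(\nabla v)$ has a unique minimizer $w$ in $\mathcal C$.

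For $h\in\R^{n+1}$, the functions
$$w_1=\max\bigl(w,\,w(\cdot+h)-(L+1)|h|\bigr),\qquad w_2=\min\bigl(w,\,w(\cdot-h)+(L+1)|h|\bigr)$$
belong to $\mathcal C$, since both obstacles are $(L+1)$-Lipschitz. If $D=\{w_1>w\}$, then $\{w_2<w\}=D+h$, and hence
$$I(w_1)-I(w)=\int_D\bigl(F(\nabla w(x+h))-F(\nabla w(x))\bigr)\,dx=I(w)-I(w_2).$$
Both sides must vanish, so $w_1=w$. Thus $w$ is $(L+1)$-Lipschitz. Consequently $w-t\vphi\in\mathcal C$ for small $t>0$ whenever $0\leq\vphi\in C_c^\infty(\Omega\cap\{w>\psi_-\})$, which gives $\AZ w\geq0$ in $\Omega\cap\{w>\psi_-\}$. Likewise, $\AZ w\leq0$ in $\Omega\cap\{w<\psi_+\}$. These two open sets cover $\Omega$.
\end{proof}

\subsection{The gradient on the singular set}
The stress-energy tensor of $u$ is the matrix
$$(T_u)_{ij}=\partial_iu\;a_j(\nabla u)-F(\nabla u)\,\delta_{ij}.$$
When everything is smooth, its row-wise divergence is $\nabla u\,\AZ u$. For a unit vector $e$, denote
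$$\overline D_eu(x)=\limsup_{s\to0^+}\frac{u(x+se)-u(x)}s.$$

\begin{lemma}\label{lemb}
Let $u\in\MM(\Omega)$ be $L$-Lipschitz. There is a Borel vector field $b_u$, with $|b_u|\leq L$, such that $\dv T_u=b_u\,\mu_u$ in $\Omega$. For each unit vector $e$,
\begin{equation}\label{eqdini}
b_u\cdot e\leq\overline D_eu\qquad\mbox{$\mu_u^+$-a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For $V\in C_c^\infty(\Omega;\R^{n+1})$ and small $s>0$, let $u_s(x)=u(x+sV(x))$. Changing variables and using that $F$ is $C^1$, we get
$$\int\bigl(F(\nabla u_s)-F(\nabla u)\bigr)=s\int\sum_{i,j}(T_u)_{ij}\,\partial_jV_i+o(s).$$
By convexity, the left hand side is at least $\int a(\nabla u)\cdot\nabla(u_s-u)=-\int(u_s-u)\,d\mu_u$. Therefore
$$\langle\dv T_u,V\rangle\leq\liminf_{s\to0^+}\int\frac{u_s-u}s\,d\mu_u\leq L\int|V|\,d|\mu_u|.$$
Applied to $\pm V$, this gives the existence of $b_u$. For $V=\vphi e$ with $\vphi\geq0$, Fatou's lemma yields
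$$\int\vphi\,(b_u\cdot e-\overline D_eu)\,d\mu_u^+\leq2L\int\vphi\,d\mu_u^-.$$
Since $\mu_u^+$ and $\mu_u^-$ are mutually singular, \eqref{eqdini} follows.
\end{proof}

Under the hypotheses of Lemma \ref{lemstab} we have $T_{u_k}\to T_u$ in $L^1_{loc}$, and so
\begin{equation}\label{eqmom}
b_{u_k}\,\mu_{u_k}\to b_u\,\mu_u\quad\mbox{weakly.}
\end{equation}

\section{A maximal inequality via an obstacle problem}\label{sec3}

In this section $\Omega$ is bounded and $u\in\MM(\Omega)$ is $L$-Lipschitz. We denote by $\partial u(x)$ the set of subgradients of $u$ at $x$, that is, of vectors $\xi$ such that
$$u(y)\geq u(x)+\xi\cdot(y-x)-o(|y-x|)\quad\mbox{as $y\to x$.}$$
Theorem \ref{teoA} rests on the following proposition, which upgrades the upper limit in \eqref{eqdini} to a lower limit.

\begin{proposition}\label{propmain}
We have $b_u(x)\in\partial u(x)$ for $\mu_u^+$-a.e.\ $x$.
\end{proposition}

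Fix a unit vector $e$ and $\lambda\in\R$, and put $\Lambda=L+|\lambda|+1$. For $\tau>0$ define
$$\psi_\tau(x)=\min_{0\leq s\leq\tau}\bigl(u(x+se)-\lambda s\bigr),$$
$$Z_\tau(u)=\{\psi_\tau=u\}=\{x:\,u(x+se)\geq u(x)+\lambda s\ \mbox{ for all }0\leq s\leq\tau\}.$$
The sets $Z_\tau(u)$ are closed and grow as $\tau$ decreases. The function $\psi_\tau$ is $L$-Lipschitz and $u-\Lambda\tau<\psi_\tau\leq u$. Let $w_\tau$ be given by Lemma \ref{lemobs} with the obstacles $u-\Lambda\tau$ and $\psi_\tau$. We call it the {\it cut} of $u$ with parameters $e,\lambda,\tau$. By Lemma \ref{lemkato},
\begin{equation}\label{eqg}
\mu_{w_\tau}^-\leq\mu_u^-,\qquad\mu_{w_\tau}^+|_{\{w_\tau=u\}}=g_\tau\,\mu_u^+,\quad\mbox{where }\ 0\leq g_\tau\leq\chi_{\{w_\tau=u\}}\leq\chi_{Z_\tau(u)}.
\end{equation}

\begin{lemma}\label{lemkey}
As measures in $\Omega$,
\begin{equation}\label{eqkey1}
(b_{w_\tau}\cdot e-\lambda)\,\mu_{w_\tau}\leq(b_{w_\tau}\cdot e-\lambda)\,g_\tau\,\mu_u^++\Lambda\,\mu_u^-.
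\end{equation}
Moreover, for every Borel set $S\Subset\Omega$,
\begin{equation}\label{eqkey2}
\int_S(b_u\cdot e-\lambda)\,d\mu_u^+\leq\liminf_{\tau\to0}\int_S(b_{w_\tau}\cdot e-\lambda)\,g_\tau\,d\mu_u^+.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w_\tau$. Suppose that $w(x)=\psi_\tau(x)<u(x)$. Then the minimum defining $\psi_\tau(x)$ is attained at some $s>0$, and for $0<t<s$,
$$w(x+te)\leq\psi_\tau(x+te)\leq u(x+se)-\lambda(s-t)=w(x)+\lambda t.$$
Thus $\overline D_ew(x)\leq\lambda$. Since $\mu_w^+$ is carried by $\{w=\psi_\tau\}$, we deduce from \eqref{eqdini} that $b_w\cdot e\leq\lambda$ at $\mu_w^+$-a.e.\ point of $\{w<u\}$. Together with \eqref{eqg} and $|b_w\cdot e-\lambda|\leq\Lambda$, this proves \eqref{eqkey1}.

As $\tau\to0$, $w_\tau\to u$ uniformly. By Lemma \ref{lemstab} and \eqref{eqmom}, the left hand side of \eqref{eqkey1} converges weakly to $(b_u\cdot e-\lambda)\mu_u$. Hence, for $0\leq\vphi\in C_c(\Omega)$,
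$$\int\vphi\,(b_u\cdot e-\lambda)\,d\mu_u^+\leq\liminf_{\tau\to0}\int\vphi\,(b_{w_\tau}\cdot e-\lambda)\,g_\tau\,d\mu_u^++2\Lambda\int\vphi\,d\mu_u^-.$$
The factors multiplying $\vphi$ are bounded by $\Lambda$, uniformly in $\tau$. By mutual singularity, we may let $\vphi$ tend to $\chi_S$ in $L^1(\mu_u^+)$ and to $0$ in $L^1(\mu_u^-)$. This gives \eqref{eqkey2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmain}]
If $S$ is disjoint from $\bigcup_{\tau>0}Z_\tau(u)$, the right hand side of \eqref{eqkey2} vanishes. So $\mu_u^+$-a.e.\ point of $\{b_u\cdot e>\lambda\}$ belongs to some $Z_\tau(u)$. We apply this to all rational $\lambda$ and all $e$ in a countable dense subset of the sphere. For $\mu_u^+$-a.e.\ $x$ and all such $e$, we obtain
$$\liminf_{s\to0^+}\frac{u(x+se)-u(x)}s\geq b_u(x)\cdot e.$$
The difference quotients are $L$-Lipschitz in $e$, and therefore $b_u(x)\in\partial u(x)$.
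\end{proof}

Feeding the proposition back into \eqref{eqkey2}, we find that a cut loses almost no mass where the subgradient is unique.

\begin{lemma}\label{lemmass}
Let $S\Subset\Omega$ be a Borel set such that $\partial u(x)$ has at most one element for each $x\in S$, and $b_u\cdot e>\lambda$ holds $\mu_u^+$-a.e.\ in $S$. Then $b_{w_\tau}=b_u$ holds $\mu_u^+$-a.e.\ in $S\cap\{g_\tau>0\}$, and $g_\tau\to1$ in $L^1(\mu_u^+|_S)$ as $\tau\to0$.
\end{lemma}

\begin{proof}
If $w_\tau(x)=u(x)$, then $\partial w_\tau(x)\subset\partial u(x)$, because $w_\tau\leq u$. So the first assertion follows from Proposition \ref{propmain}, applied to $u$ and to $w_\tau$. Now \eqref{eqkey2} becomes
$$\limsup_{\tau\to0}\int_S(b_u\cdot e-\lambda)\,(1-g_\tau)\,d\mu_u^+\leq0,$$
which implies the second one.
\end{proof}

\section{Proof of Theorem \ref{teoA}}\label{sec4}

The statement is local, so we assume that $\Omega$ is bounded and that $u\in\MM(\Omega)$ is $L$-Lipschitz. By symmetry, it is enough to prove the assertions for $\mu^+$.

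\subsection{Rectifiability}
The points where $u$ has two different subgradients lie in a countable union $\Gamma$ of Lipschitz graphs. This is classical (compare \cite{AAC}), and the proof is short. Given rational vectors $\xi_1\neq\xi_2$ and $k\geq1$, consider the set of those $x$ such that
$$u(y)\geq u(x)+\xi_i\cdot(y-x)-\tfrac14|\xi_1-\xi_2|\,|y-x|\quad\mbox{for $|y-x|<1/k$ and $i=1,2$.}$$
These sets cover the points in question. If $x,y$ belong to one of them and $|x-y|<1/k$, adding the inequalities gives $|(\xi_1-\xi_2)\cdot(y-x)|\leq\frac12|\xi_1-\xi_2|\,|y-x|$. So each set is locally contained in a Lipschitz graph.

In view of \eqref{eqdens}, part (a) is a consequence of the next lemma.

\begin{lemma}
We have $\Theta^{n,*}(x,|\mu|)=0$ for $\mu^+$-a.e.\ $x\in\Omega\setminus\Gamma$.
\end{lemma}

\begin{proof}
Let $m=2n+2$ and $\delta>0$. It suffices to show that every compact set $S\subset\Omega\setminus\Gamma$ with $\mu^+(S)>0$ contains a point where $\Theta^{n,*}(x,|\mu|)\leq2^m\delta$.

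Fix a smooth $\vphi$ with $\chi_{B_1}\leq\vphi\leq\chi_{B_2}$. By \eqref{eqgrowth}, there is $C_1$ such that every $(L+m)$-Lipschitz $w\in\MM(\Omega)$ satisfies $|\mu_w|(B(x,3r))\leq C_1r^n$ for $|\mu_w|$-a.e.\ $x$ and all sufficiently small $r$. By Lemma \ref{lemstab} and compactness, there is $\eta>0$ such that
\begin{equation}\label{eqsmall}
\Bigl|\int\vphi\,d\mu_v\Bigr|\leq\delta
\end{equation}
whenever $v\in\MM(B_3)$ is $(L+m)$-Lipschitz, $|\mu_v|(B_3)\leq C_1$, and $|v(y)-\xi\cdot y|\leq3m\eta$ in $B_3$ for some $|\xi|\leq L$.

Choose $|\xi|\leq L$ and a Borel set $S_0\subset S$ with $\mu^+(S_0)>0$ on which $|b_u-\xi|<\eta$. Let $e_1,\ldots,e_m$ be the coordinate vectors and their opposites, and set $\lambda_j=\xi\cdot e_j-\eta$. Starting from $u_0=u$, we let $u_j$ be the cut of $u_{j-1}$ with parameters $e_j,\lambda_j,\tau_j$. We claim that $\tau_j$ and Borel sets $S_j\subset S_{j-1}$ with $\mu^+(S_j)>0$ can be chosen so that
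$$u_j=u,\qquad b_{u_j}=b_u,\qquad 2^{-j}\mu^+\leq\mu_{u_j}^+\leq\mu^+\qquad\mbox{on $S_j$.}$$
Indeed, on $S_{j-1}$ the set $\partial u_{j-1}(x)\subset\partial u(x)$ has at most one element, and $b_{u_{j-1}}\cdot e_j>\lambda_j$. So Lemma \ref{lemmass} applies to $u_{j-1}$. For $\tau_j$ small, we take for $S_j$ the part of $S_{j-1}$ where $g_{\tau_j}\geq1/2$, minus a null set.

The function $w=u_m$ is $(L+m)$-Lipschitz and, by the definition of the cuts,
$$w(y)\leq u\Bigl(y+\sum_js_je_j\Bigr)-\sum_j\lambda_js_j\qquad\mbox{for all $y$ and $0\leq s_j\leq\tau_j$.}$$
For $x\in S_m$ and $y$ close to $x$, the choice $s_j=((x-y)\cdot e_j)_+$ gives
$$w(y)\leq w(x)+\xi\cdot(y-x)+m\eta\,|y-x|.$$
On the other hand, $b_u(x)=b_w(x)\in\partial w(x)$ for $\mu^+$-a.e.\ $x\in S_m$, by Proposition \ref{propmain}. For such $x$ and $y$ close to $x$,
$$w(y)\geq w(x)+\xi\cdot(y-x)-2\eta\,|y-x|.$$
Hence \eqref{eqsmall} applies to $v=w_{x,r}$ for $\mu^+$-a.e.\ $x\in S_m$ and all small $r$, and we get
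$$2^{-m}\mu^+(S_m\cap B(x,r))\leq\mu_w^+(B(x,r))\leq\delta\,r^n+\mu_w^-(B(x,2r)).$$
By differentiation of measures and \eqref{eqgrowth}, both $\mu_w^-(B(x,2r))$ and $|\mu|(B(x,r))-\mu^+(S_m\cap B(x,r))$ are $o(r^n)$ for $\mu^+$-a.e.\ $x\in S_m$. The lemma follows.
\end{proof}

\subsection{Application of the maximum principle}
For part (b) we only need to compare solutions with affine functions, and Hopf's barrier does this.

\begin{lemma}\label{lemhopf}
Let $F$ be regular. Suppose that $v$ is Lipschitz, $l$ is affine, and $\AZ v=0$ and $v\geq l$ in $B(z,R)$. If $v(z)>l(z)$, then there is $c>0$ such that $v(x)-l(x)\geq c\,(R-|x-z|)$ in $B(z,R)$.
\end{lemma}

\begin{proof}
Take $0<\rho<R$ with $v>l$ in $\overline{B(z,\rho)}$, and let $\phi(x)=\ve(e^{-N|x-z|^2}-e^{-NR^2})$. In the annulus $\rho<|x-z|<R$, the ratio of the eigenvalues of $D^2F(\nabla l+\nabla\phi)$ is bounded independently of $N$, provided that $\ve$ is small depending on $N$. This follows from homogeneity if $\nabla l=0$ and $F$ is homogeneous, and from continuity otherwise. So $\AZ(l+\phi)\geq0$ in the annulus for $N$ large and $\ve$ small. Decreasing $\ve$ if necessary, the comparison principle gives $v\geq l+\phi$ there.
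\end{proof}

By this lemma and its symmetric version, a solution in a connected open set which touches an affine function from one side coincides with it.

Let $x\notin J$ be such that $b_u(x)\in\partial u(x)$. By Lemma \ref{lemstab}, any limit $U$ of $u_{x,r}$ along a sequence $r\to0$ solves $\AZ U=0$ in $\R^{n+1}$. Also $U(y)\geq b_u(x)\cdot y$, with equality at the origin. Thus $U(y)=b_u(x)\cdot y$, and $u$ is differentiable at $x$.

Next we consider $J$. We use part (a), differentiation of measures, and Rademacher's theorem on each Lipschitz graph. For $\mu^+$-a.e.\ $x\in J$, they provide a hyperplane $H=\nu^\perp$ with $|\nu|=1$, a number $\theta>0$ and a vector $\xi\in H$ such that every limit $U$ of $u_{x,r}$ satisfies
\begin{equation}\label{eqclass}
\mu_U=\theta\,\HH^n|_H,\qquad\dv T_U=b_u(x)\,\mu_U,\qquad U(y)=\xi\cdot y\ \mbox{ on $H$.}
\end{equation}
The class of $L$-Lipschitz functions with these properties is compact, and invariant under $U\mapsto U_{z,\rho}$ for $z\in H$, $\rho>0$. For $y\notin H$, set $q_U(y)=(U(y)-\xi\cdot y)/(y\cdot\nu)$.

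Suppose first that $q_U$ equals a constant $\beta$ in $H^+=\{y\cdot\nu>0\}$ and a constant $\gamma$ in $H^-=\{y\cdot\nu<0\}$. With $f(t)=F(\xi+t\nu)$, computing the jumps across $H$ in \eqref{eqclass} gives
$$\theta=f'(\beta)-f'(\gamma),\qquad
\theta\,b_u(x)\cdot\nu=\bigl[tf'(t)-f(t)\bigr]_\gamma^\beta=\int_{f'(\gamma)}^{f'(\gamma)+\theta}(f')^{-1}(s)\,ds.$$
The last integral is strictly increasing in $\gamma$. So these equations determine $\gamma$ and $\beta$, and $\gamma<\beta$.

Now let $U$ be any function in the class, and let $\beta'$ be the supremum or the infimum of $q_U$ in $H^+$. Take $z_k\in H$ and $\rho_k>0$ with $q_U(z_k+\rho_k\nu)\to\beta'$, and let $V$ be a limit of $U_{z_k,\rho_k}$. Then $q_V$ attains its extreme value $\beta'$ over $H^+$ at $\nu$, and so $q_V\equiv\beta'$ in $H^+$. Repeating the operation for $V$ in $H^-$, we obtain a function of the type considered above. Hence $\beta'=\beta$. This shows that $q_U\equiv\beta$ in $H^+$, and likewise $q_U\equiv\gamma$ in $H^-$. Therefore the only possible limit is
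$$U(y)=\max\bigl((\xi+\beta\nu)\cdot y,\,(\xi+\gamma\nu)\cdot y\bigr).$$
The proof of Theorem \ref{teoA} is complete. \qed

\section{Proof of Theorem \ref{teoC} using a packing argument}

We call {\it wedge} a function $P(y)=\max(\xi_1\cdot y,\xi_2\cdot y)$ with $\xi_1\neq\xi_2$, and we put $H_P=(\xi_1-\xi_2)^\perp$. The measure $\mu_P$ is a positive multiple of $\HH^n|_{H_P}$. We have just seen that the blow-up at $\mu^+$-a.e.\ point of $J$ is a wedge.

\subsection{A quantitative form of the maximal inequality}
The next lemma turns information at one scale into information at all smaller scales. The sets $Z_\tau$ are those of Section \ref{sec3}.

\begin{lemma}\label{lemquant}
Let $P$ be an $L$-Lipschitz wedge, $e$ a unit vector, and $\lambda<P(e)$. There are $\ve,\tau,c>0$ such that, if $u\in\MM(B_1)$ is $L$-Lipschitz, $\mu_u\geq0$, and $|u-P|\leq\ve$ in $B_1$, then
$$\mu_u(B_{1/2}\cap Z_\tau(u))\geq c.$$
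\end{lemma}

\begin{proof}
We will take $\tau<1/2$. So, truncating $u$ between $P-\ve$ and $P+\ve$, we may assume that $|u-P|\leq\ve$ everywhere. Say that $P(e)=\xi_1\cdot e$. Choose $\xi\neq\xi_1$ in the segment $[\xi_1,\xi_2]$ with $\xi\cdot e>\lambda$, and let $P'(y)=\max(\xi_1\cdot y,\xi\cdot y)$. Then $P'\leq P$, with equality on $H_P=H_{P'}$. By Proposition \ref{propmain}, $b_{P'}\in[\xi_1,\xi]$, and so $b_{P'}\cdot e>\lambda$.

Let $v\in\MM(B_1)$ be given by Lemma \ref{lemobs} with the obstacles
$$\psi_-=P'-2\ve,\qquad\psi_+=\min\bigl(u,\,P'+\ve+2L\dist(\cdot,B_1^c)\bigr).$$
The open set $\{v>P'+\ve\}$ is contained in $B_1\setminus H_P$, and $\AZ v\geq0=\AZ P'$ in it. By comparison it is empty, so $|v-P'|\leq2\ve$. In $B_{1/2}$ we have $\psi_+=u$. Hence, by Lemma \ref{lemkato},
$$0\leq\mu_v\leq\chi_{\{v=u\}}\,\mu_u\quad\mbox{in $B_{1/2}$.}$$

Let $w$ be the cut of $v$ with parameters $e,\lambda,\tau$. Since $v\leq u$, we have $Z_\tau(v)\cap\{v=u\}\subset Z_\tau(u)$. Fix a continuous $\vphi$ with compact support in $B_{1/2}$, with $0\leq\vphi\leq1$ and $\vphi(0)=1$. By \eqref{eqg} and \eqref{eqkey1},
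$$\int\vphi\,(b_w\cdot e-\lambda)\,d\mu_w\leq C(L,\lambda)\,\mu_u(B_{1/2}\cap Z_\tau(u)).$$
Finally, $|w-P'|\leq2\ve+C\tau$. By Lemma \ref{lemstab} and \eqref{eqmom}, as $\ve,\tau\to0$ the left hand side tends to $\int\vphi\,(b_{P'}\cdot e-\lambda)\,d\mu_{P'}>0$, uniformly in $u$.
\end{proof}

\subsection{Dyadic cubes and Carleson families}
Let $E$ be as in Theorem \ref{teoC}, let $\sigma=\HH^n|_E$, and let $\DD$ be a lattice of dyadic cubes of $E$; see \cite[Chapter I.3]{DS}. Each $Q\in\DD$ has a side length $\ell(Q)\geq\diam Q$ with $\sigma(Q)\approx\ell(Q)^n$. It also has a ball $B_Q$, centered at a point $x_Q\in Q$, such that $r(B_Q)\approx\ell(Q)$, $r(B_Q)\leq\diam E$ and $E\cap2B_Q\subset Q$. A family $\FF\subset\DD$ is Carleson if $\sum_{Q\in\FF,\,Q\subset R}\sigma(Q)\lesssim\sigma(R)$ for all $R\in\DD$.

We say that $Q$ is {\it $\delta$-bad} if there is $x\in Q$ such that every hyperplane through $x$ contains a point $y\in B(x,\ell(Q))$ with $\dist(y,E)\geq\delta\,\ell(Q)$. As in \cite{NToV}, we rely on the following criterion of David and Semmes \cite[Chapter II.3]{DS}.

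\begin{theorem}\label{teoDS}
If the $\delta$-bad cubes form a Carleson family for every $\delta>0$, then $E$ is uniformly $n$-rectifiable.
\end{theorem}

We also need two standard facts.

\begin{lemma}\label{lempack}
\begin{itemize}
\item[(a)] Let $\FF\subset\DD$. Suppose that each $R\in\FF$ has a subset $G$ with $\sigma(G)\geq c\,\sigma(R)$ such that the cubes $Q\in\FF$, $Q\subset R$, which meet $G$ satisfy $\sum\sigma(Q)\leq C\sigma(R)$. Then $\FF$ is Carleson, with constant $C/c$.
\item[(b)] Let $R\in\DD$, $G\subset R$ and $K>1$. Consider the cubes $Q\subset R$ which meet $G$ and for which there is $x\in E$ with $\dist(x,Q)\leq K\ell(Q)$ and $\dist(x,G)\geq\ell(Q)/K$. They satisfy $\sum\sigma(Q)\leq C(K)\,\sigma(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), the maximal cubes of $\FF$ inside $R$ which miss $G$ have total measure at most $(1-c)\sigma(R)$. Iterate and sum the geometric series. In (b), $\dist(\cdot,G)\approx\ell(Q)$ on the ball $B(x,\ell(Q)/(2K))$, so these balls have bounded overlap.
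\end{proof}

For $R\in\DD$, let $u^R$ and $\mu^R$ be the function and the measure that the hypothesis of Theorem \ref{teoC} provides for $B_R$. By \eqref{eqdens}, $\mu^R\lesssim\sigma$ in $2B_R$. The functions $u^R_Q:=(u^R)_{x_Q,\ell(Q)}$ belong to the space $\mathcal X$ of $L$-Lipschitz functions vanishing at the origin, which is compact under locally uniform convergence. We say that $\NN\subset\mathcal X$ is {\it rare} if there is $C$ such that
$$\sum_{Q\subset R:\;Q\cap B_R\neq\varnothing,\;u^R_Q\in\NN}\sigma(Q)\leq C\,\sigma(R)\qquad\mbox{for all $R\in\DD$.}$$

\begin{lemma}\label{lemrare}
Let $U\in\mathcal X\cap\MM(\R^{n+1})$, and suppose that $U_{y,\rho}$ converges to a wedge $P$ as $\rho\to0$, for some $y\in\supp\mu_U$. Then either $\supp\mu_U$ is a hyperplane or $U$ has a rare neighborhood.
\end{lemma}

\begin{proof}
Assume first that
\begin{equation}\label{eqrigid}
U(y'+h)-U(y')\geq P(h)\qquad\mbox{for all $y'\in\supp\mu_U$ and $h\in\R^{n+1}$.}
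\end{equation}
Then $P(y-y')+P(y'-y)\leq0$ for $y'\in\supp\mu_U$, which means that $\supp\mu_U\subset y+H_P$. So $U_{y,1}\geq P$, and $U_{y,1}$ is a solution on each side of $H_P$. Apply Lemma \ref{lemhopf} in balls tangent to $H_P$ at the origin. Since $U_{y,\rho}\to P$, we must have $U_{y,1}=P$ at their centers, and hence everywhere. Thus $\supp\mu_U=y+H_P$.

If \eqref{eqrigid} fails, there are $y'\in\supp\mu_U$, a unit vector $e$, $s_0>0$ and $\lambda<P(e)$ such that $U(y'+s_0e)-U(y')<\lambda s_0$. Let $\ve,\tau,c$ be given by Lemma \ref{lemquant}. We can choose $0<\rho<1$ and then a neighborhood $\NN$ of $U$ so that every $V\in\NN$ satisfies:
\begin{itemize}
\item[(i)] $|V_{y,\rho}-P|\leq\ve$ in $B_1$;
\item[(ii)] $V(z+s_0e)-V(z)<\lambda s_0$ for $z\in B(y',2\rho)$;
\item[(iii)] $\AZ V$ does not vanish identically in $B(y',\rho)$.
\end{itemize}
For (iii) we have used Lemma \ref{lemstab}. Let us check that $\NN$ is rare.

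Fix $R\in\DD$ and write $Z_t=Z_t(u^R)$. For a large constant $K$, let $\FF$ be the family of cubes $Q$ with the following two properties. First, $\sigma(Q\cap Z_{\ell(Q)/K})\geq\sigma(Q)/K$. Second, there is $x\in E$ with $\dist(x,Q)\leq K\ell(Q)$ and $\dist(x,Z_{K\ell(Q)})\geq\ell(Q)/K$.

This family is Carleson, with a constant independent of $R$. Indeed, given $R'\in\FF$, let $G=R'\cap Z_{\ell(R')/K}$. If $\ell(Q)\leq\ell(R')/K^2$, then $G\subset Z_{K\ell(Q)}$. So, apart from boundedly many generations, the cubes of $\FF$ inside $R'$ which meet $G$ are as in Lemma \ref{lempack} (b), and Lemma \ref{lempack} (a) applies.

Now let $Q\subset R$ meet $B_R$ and satisfy $u_Q^R\in\NN$, and put $\ell=\ell(Q)$. Discarding boundedly many generations, we may assume that $B(x_Q+\ell y,\ell)$ and $B(x_Q+\ell y',\ell)$ lie in $2B_R$. By (i) and Lemma \ref{lemquant},
$$\sigma\bigl(B(x_Q+\ell y,\rho\ell)\cap Z_{\tau\rho\ell}\bigr)\gtrsim(\rho\ell)^n.$$
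A fixed part of this set lies in a single cube $Q'\subset R$ of the generation of $Q$. By (iii), there is a point $x\in E\cap B(x_Q+\ell y',\rho\ell)$, and by (ii), $\dist(x,Z_{s_0\ell})\geq\rho\ell$. Hence $Q'\in\FF$ if $K$ is large enough, independently of $Q$ and $R$. The map $Q\mapsto Q'$ has bounded multiplicity, so $\NN$ is rare.
\end{proof}

\subsection{End of the proof}
Fix $0<\delta<1$. For $R\in\DD$, let
$$G_R=\{x\in E\cap B_R:\ \mu^R(B(x,r))\geq c_1r^n\ \mbox{ for all }0<r\leq r(B_R)\}.$$
By Besicovitch's covering theorem and AD-regularity, $\mu^R(B_R\setminus G_R)\lesssim c_1\,r(B_R)^n$. So, for $c_1$ small, $\sigma(G_R)\gtrsim\mu^R(G_R)\gtrsim\sigma(R)$. Let $\mathcal B(R)$ be the family of $\delta$-bad cubes $Q\subset R$ which meet $G_R$ and satisfy $\dist(x,G_R)<\delta\,\ell(Q)/2$ for all $x\in Q$. By Theorem \ref{teoDS} and both parts of Lemma \ref{lempack}, it suffices to show that
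\begin{equation}\label{eqfinal}
\sum_{Q\in\mathcal B(R)}\sigma(Q)\lesssim\sigma(R).
\end{equation}

Let $\mathcal K\subset\mathcal X$ be the compact set of all limits $U=\lim u^{R_k}_{Q_k}$ with $Q_k\in\mathcal B(R_k)$ and $\ell(Q_k)/\ell(R_k)\to0$. Take such a limit, and let $\pi_k(x)=(x-x_{Q_k})/\ell(Q_k)$. By Lemma \ref{lemstab}, $\mu_U$ is a positive measure in $\R^{n+1}$, the weak limit of the rescaled measures $\mu^{R_k}$. Let $x_k\in Q_k$ be as in the definition of a $\delta$-bad cube, and let $z_k\in G_{R_k}$ satisfy $|z_k-x_k|<\delta\,\ell(Q_k)/2$. Along a subsequence, $\pi_k(z_k)$ converges to a point $z$. The definition of $G_{R_k}$ ensures that $z\in\supp\mu_U$.

Observe that $\dist(\cdot,\pi_k(E))\to0$ uniformly on bounded subsets of $\supp\mu_U$. If this support were a hyperplane, the parallel hyperplane through $x_k$ would contradict the choice of $x_k$ for large $k$. So it is not a hyperplane. Further, $\mu_U$ is dominated by a weak limit of rescalings of $\sigma$, and so it is carried by an AD-regular set. By \eqref{eqdens} and Theorem \ref{teoA} (b), $U$ blows up to a wedge at $\mu_U$-a.e.\ point. Lemma \ref{lemrare} now shows that $U$ has a rare neighborhood.

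By compactness, $\mathcal K$ is contained in a rare open set $\NN$. By the definition of $\mathcal K$, there is $c>0$ such that $u_Q^R\in\NN$ whenever $Q\in\mathcal B(R)$ and $\ell(Q)\leq c\,\ell(R)$. This proves \eqref{eqfinal} and Theorem \ref{teoC}. \qed

\section{Proof of Theorem \ref{teoB}}

\subsection{Purely unrectifiable sets are removable}
Let $u$ be locally Lipschitz in $\Omega$, with $\AZ u=0$ in $\Omega\setminus E$. Fix a ball $B\Subset\Omega$ and extend $u|_B$ to a Lipschitz function. We do not know in advance that $\AZ u$ is a measure, so we consider the function $w_\tau\in\MM(B)$ given by Lemma \ref{lemobs} with the obstacles $u\pm\tau$.

Lemma \ref{lemkato}, applied in $B\setminus E$, shows that $\mu_{w_\tau}$ is carried by $E$. By \eqref{eqdens} and Theorem \ref{teoA} (a), $|\mu_{w_\tau}|$ is $n$-rectifiable. As $E$ is purely $n$-unrectifiable, $\mu_{w_\tau}=0$. Letting $\tau\to0$ and using Lemma \ref{lemstab}, we get $\AZ u=0$ in $B$.

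\subsection{A linear estimate}
For the Laplacian, the converse follows by duality from the boundedness of the Riesz transform on Lipschitz graphs. We replace duality by an equation whose source switches off where the gradient is large. To see that the source stays on in a large set, we use the following estimate. We write the points of $\R^{n+1}$ as $(x,t)\in\R^n\times\R$ and set
$$\|g\|_*^2=\int_{t\neq0}|g|^2\,|t|\,dx\,dt.$$
Derivatives inside this norm are taken in each open half-space.

\begin{lemma}\label{lemlin}
Let $U$ be Lipschitz, let $X$ be a bounded vector field, and let $f$ be a bounded function, all with compact support. Suppose that $\Delta U=\dv X+f$ in $\R^{n+1}$ and that
$$M:=\|\nabla X\|_*+\|f\|_*+\int\|f(\cdot,t)\|_2\,dt<\infty.$$
Then $\|D^2U\|_*\lesssim M$, and $\|\nabla U(\cdot,t)\|_2\lesssim M+\|X(\cdot,t)\|_2$ for a.e.\ $t$. The constants depend only on $n$.
\end{lemma}

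\begin{proof}
Let $y(t)$, $q(t)$, $g(t)$ be the Fourier transforms in $x$ of $U$, $X$, $f$ at a frequency $\omega$, and let $k=|\omega|$. Then
$$y''-k^2y=S:=q_{n+1}'+i\sum_{j\leq n}\omega_jq_j+g.$$
Convolving with the fundamental solution $-e^{-k|t|}/(2k)$, we obtain
$$k|y|+|y'-q_{n+1}|\lesssim k\,e^{-k|\cdot|}*|q|+\int|g|\lesssim\Bigl(k\int|q|^2\Bigr)^{1/2}+\int|g|.$$
Integration by parts on each half-line gives
$$k\int|q|^2=-2k\operatorname{Re}\int_{t\neq0}t\,\bar q\cdot q'\leq\int_{t\neq0}|t|\,(|q'|^2+k^2|q|^2).$$
By Plancherel's theorem and Minkowski's inequality, the second estimate follows, and also $\|\nabla_xU(\cdot,0)\|_2\lesssim M$. Multiplying the equation by $k^2t\,\bar y$, we get
$$\int_0^\infty t\,(k^2|y'|^2+k^4|y|^2)=\tfrac12k^2|y(0)|^2-\operatorname{Re}\int_0^\infty t\,k^2S\,\bar y,$$
and similarly for $t<0$. Since $y''=k^2y+S$, this yields $\|D^2U\|_*\lesssim\|\nabla_xU(\cdot,0)\|_2+\|\nabla X\|_*+\|f\|_*\lesssim M$.
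\end{proof}

\subsection{Construction of a Lipschitz solution}
Suppose that $E$ is not purely $n$-unrectifiable and that $F$ is $C^2$ near $\xi_0$, with $D^2F(\xi_0)$ positive definite. Subtracting $\xi_0\cdot x$ from the unknown and a constant from $a$, and making a linear change of variables, we may assume that $\xi_0=0$, $a(0)=0$ and $Da(0)=I$.

Let $\eta>0$ be a small constant depending only on $n$. We replace $a(\xi)$ by $a(\ve\xi)/\ve$, which amounts to multiplying the unknown by a constant, and we interpolate with the identity in $1<|\xi|<2$. For $\ve$ small we obtain $|Da-I|\leq\eta$ everywhere. The interpolation is harmless, because our solution will be $1$-Lipschitz. Below, the implicit constants depend only on $n$.

The set $E$ meets some $C^1$ hypersurface in positive measure. After a rigid motion and a dilation about a density point, we may assume that
$$E\supset\{(x,\gamma(x)):x\in K\},$$
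where $K$ is a compact subset of the unit ball of $\R^n$ with at least half of its measure, and $\gamma$ is $\eta$-Lipschitz and vanishes for $|x|\geq2$. Fix $R\geq10$ with $E\subset B_R$. We use the Dahlberg-Kenig-Stein change of variables (see \cite{Dah})
$$\Phi(x,t)=\bigl(x,\,t+\gamma*\phi_{|t|}(x)\bigr),$$
where $\phi_s$ is a standard mollifier. Then $|\Phi-\mathrm{id}|+|D\Phi-I|\lesssim\eta$ and, by Plancherel's theorem, $\|D^2\Phi\|_*\lesssim\|\nabla\gamma\|_2\lesssim\eta$.

Let $\vartheta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ in $[0,1/2]$ and to $0$ in $[1,\infty)$. For $0<\kappa\leq\eta$ and $0<h<1/2$, let $u=u_h\in W_0^{1,2}(B_{2R})$ solve
\begin{equation}\label{eqswitch}
\dv a(\nabla u)=f_h:=\frac\kappa h\,\chi_{\Phi(K\times(0,h))}\,\vartheta(|\nabla u|).
\end{equation}
A solution exists by Schauder's fixed point theorem. Indeed, the operator on the left has a Lipschitz inverse from $W^{-1,2}$ to $W_0^{1,2}$, and the right hand side depends continuously on $u$ and stays in a bounded subset of $L^2$. By difference quotients, $u\in W^{2,2}_{loc}$ and $\dv(Da(\nabla u)\nabla\partial_eu)=\partial_ef_h$ for each unit vector $e$.

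We have $a(\nabla u)=A\nabla u$ with $|A-I|\leq\eta$, and $f_h$ is the $t$-derivative of a function bounded by $2\kappa$. So $|u|\leq C(R)\kappa$, by \cite[Theorem 8.16]{GT}. As $f_h$ vanishes outside $B_2$, Caccioppoli's inequality for $u$ and the local boundedness estimate for $\partial_eu$ give $|\nabla u|\leq C(R)\kappa$ in $B_R\setminus B_3$. We fix $\kappa$ so that $C(R)\kappa\leq\eta$. Now we test the equation for $\partial_eu$ in $B_R$ with $(\partial_eu-1)_+$. Since $f_h=0$ where $\partial_eu>1$, the test function must vanish. Hence
$$|\nabla u|\leq1\quad\mbox{in $B_R$.}$$

It remains to bound $\int f_h$ from below. Let $V=u\circ\Phi$ and
$$X_0=\nabla V-\det(D\Phi)\,(D\Phi)^{-1}\,a\bigl((D\Phi)^{-T}\nabla V\bigr).$$
In $B_6$ we have $\Delta V=\dv X_0+\det(D\Phi)\,f_h\circ\Phi$, and
$$|X_0|\lesssim\eta,\qquad|\nabla X_0|\lesssim\eta\,|D^2V|+|D^2\Phi|\quad\mbox{for $t\neq0$.}$$
Take a smooth $\zeta$ with $\chi_{B_4}\leq\zeta\leq\chi_{B_5}$, and set $U=\zeta V$ and $X=\zeta X_0$. Since $|V|+|\nabla V|\lesssim\eta$ on the support of $\nabla\zeta$, we get $\Delta U=\dv X+f$, where
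$$|f|\lesssim\frac\kappa h\,\chi_{K\times(0,h)}+\eta\,\chi_{B_5},\qquad\|\nabla X\|_*\lesssim\eta\,\|D^2U\|_*+\eta.$$
Thus $M\lesssim\eta\,\|D^2U\|_*+\eta$ in Lemma \ref{lemlin}. The norm $\|D^2U\|_*$ is finite, because $u\in W^{2,2}_{loc}$ and $\|D^2\Phi\|_*<\infty$. For $\eta$ small we can absorb it, and we obtain $M\lesssim\eta$. Therefore $\|\nabla V(\cdot,t)\|_{L^2(K)}\lesssim\eta$ for a.e.\ $t\in(0,h)$.

By Chebyshev's inequality, $|\nabla u|\circ\Phi\leq1/2$ on at least half of $K\times(0,h)$. So $\int f_h\gtrsim\kappa$, uniformly in $h$. Let $h\to0$ along a subsequence. By Lemma \ref{lemstab}, $u_h$ converges in $B_R$ to a $1$-Lipschitz function $u$ such that $\AZ u$ is a non-zero positive measure carried by $\Phi(K\times\{0\})\subset E$. Hence $E$ is not removable. \qed

\begin{thebibliography}{NToV2}

\bibitem[AAC]{AAC} G. Alberti, L. Ambrosio and P. Cannarsa, {\em On the singularities of convex functions}, Manuscripta Math. 76 (1992).

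\bibitem[BP]{BP} H. Brezis and A. C. Ponce, {\em Kato's inequality when $\Delta u$ is a measure}, C. R. Math. Acad. Sci. Paris 338 (2004).

\bibitem[CJLL]{CJLL} R. Chen, R. Jiang, B. Li and H.-Q. Li, {\em The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

\bibitem[CMT]{CMT} J. M. Conde-Alonso, M. Mourgoglou and X. Tolsa, {\em Failure of $L^2$ boundedness of gradients of single layer potentials for measures with zero low density}, Math. Ann. 373 (2019).

\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa, {\em The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem}, preprint.

\bibitem[Dah]{Dah} B. E. J. Dahlberg, {\em Poisson semigroups and singular integrals}, Proc. Amer. Math. Soc. 97 (1986).

\bibitem[Da]{Da} G. David, {\em Unrectifiable $1$-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana 14 (1998).

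\bibitem[DM]{DM} G. David and P. Mattila, {\em Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoamericana 16 (2000).

\bibitem[DS]{DS} G. David and S. Semmes, {\em Analysis of and on uniformly rectifiable sets}, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov and A. Volberg, {\em The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$}, J. Anal. Math. 122 (2014).

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, {\em Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gi]{Gi} E. Giusti, {\em Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J. M. Martell and K. Nystr\"om, {\em The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE 10 (2017).

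\bibitem[KZ]{KZ} T. Kilpel\"ainen and X. Zhong, {\em Removable sets for continuous solutions of quasilinear elliptic equations}, Proc. Amer. Math. Soc. 130 (2002).

\bibitem[LV]{LV} J. L. Lewis and A. Vogel, {\em Symmetry theorems and uniform rectifiability}, Bound. Value Probl. (2007).

\bibitem[Ma]{Ma} P. Mattila, {\em Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[MV]{MV} P. Mattila and J. Verdera, {\em Convergence of singular integrals with general measures}, J. Eur. Math. Soc. 11 (2009).

\bibitem[MMPT]{MMPT} A. Molero, M. Mourgoglou, C. Puliatti and X. Tolsa, {\em $L^2$-boundedness of gradients of single layer potentials for elliptic operators with coefficients of Dini mean oscillation-type}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem[NToV1]{NToV} F. Nazarov, X. Tolsa and A. Volberg, {\em On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014).

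\bibitem[NToV2]{NToV2} F. Nazarov, X. Tolsa and A. Volberg, {\em The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014).

\bibitem[OA]{OA} OpenAI, {\em Riesz transforms and uniform rectifiability in higher codimension}, preprint (2026), github.com/openai/math.

\bibitem[OSS]{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, {\em A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem[PPT]{PPT} L. Prat, C. Puliatti and X. Tolsa, {\em $L^2$-boundedness of gradients of single layer potentials and uniform rectifiability}, Anal. PDE 14 (2021).

\bibitem[To1]{To1} X. Tolsa, {\em Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on-Zygmund theory}, Progr. Math. 307, Birkh\"auser, 2014.

\bibitem[To2]{To2} X. Tolsa, {\em Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

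\end{thebibliography}

\end{document}
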